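# Absolutely continuous spectrum implies ballistic motion in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time position of every absolutely continuous state of a general one-dimensional Schrödinger operator or Jacobi matrix. Every such state spreads ballistically at all large times, with no time average. The asymptotic velocity exists exactly when the density of states $N$ exists on the sides to which the state escapes, and the speed at energy $E$ is then $1/(\pi N'(E))$. In particular, every almost periodic operator has strong ballistic transport on its absolutely continuous subspace. For ergodic operators on a strip we prove that the asymptotic velocity exists almost surely and that its kernel is exactly the singular subspace. An example shows that the deterministic theorem fails for band matrices.

## 1. Introduction and results

### 1.1 What was known

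Davies and Simon [DS] proved that an absolutely continuous (a.c.) state on the line splits into a part escaping to the left and a part escaping to the right. Breuer, Ryckman and Simon [BRS] computed the resulting reflection probability. Landon, Panati, Panangaden and Zwicker [LPPZ] rederived it from the scattering theory of the decoupled half-lines. These results say in which direction the particle goes. They do not say how fast it goes, or where it is at time $t$.

The best general result on the speed is the Guarneri–Combes–Last bound [Gu, Co, Las]: a state with an a.c. component moves ballistically *on average over time*. Whether the average can be removed is Open Question 4 in the survey of Damanik, Malinovitch and Young [DMY]. They note that even the lower transport exponent is not known to equal $1$. See also the introduction of [BDFY].

Apart from cases covered by scattering theory, results without time averaging have required special structure:

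* periodicity [AK, DLY];
* exponentially good periodic approximation [Fi, Yo, GS];
* quasi-periodicity, with reducibility or almost reducibility of the cocycle [Zh, ZZ, GK].

The formula $1/(\pi N')$ for the speed appears in the quasi-periodic work of Kachkovskiy [Ka], where convergence is averaged over the phase, and of Ge and Kachkovskiy [GK]. Existence of the asymptotic velocity is listed as open even for finite-gap Jacobi matrices [DMY, Open Question 5].

In the converse direction, Lebowitz asked whether ballistic motion must come from a.c. spectrum. Simon [Si1] ruled out pure point spectrum and left the singular continuous case open.

### 1.2 Setting

Let $H$ be one of the following operators.

**(J)** On $\ell^2(\mathbb Z)$, $(H\psi)(n)=a_n\psi(n+1)+b_n\psi(n)+a_{n-1}\psi(n-1)$, where $a_n>0$ is bounded and $b_n\in\mathbb R$ is arbitrary.

**(S)** On $L^2(\mathbb R)$, $H=-d^2/dx^2+V$, where $V\in L^1_{\rm loc}$ is real and $\sup_x\int_x^{x+1}V_-<\infty$. This covers the class considered in [LPPZ].

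In case (J), integrals over position are sums. We write $\psi_t=e^{-itH}\psi$, $\mu_\psi$ for the spectral measure of $\psi$, $X$ for position, and $X(t)=e^{itH}Xe^{-itH}$. If $f$ is a function of energy, $\mathbf 1[f>s]$ is the spectral projection onto $\{f>s\}$. The Davies–Simon projections are

$$P_r^\pm=\operatorname*{s-lim}_{t\to\pm\infty}\mathbf 1[X(t)>0]\,P_{\rm ac},\qquad P_l^\pm=P_{\rm ac}-P_r^\pm .$$

Let $H_r$ be the Dirichlet restriction of $H$ to $x>0$. Let $u(x,z)$ solve $Hu=zu$ with $u(0)=0$, normalized by $u(1)=1$ in (J) and $u'(0)=1$ in (S). Let $\mu$ be the spectral measure of $H_r$. Thus

$$\hat\varphi(E)=\int_{y>0}u(y,E)\varphi(y)\,dy$$

defines a unitary map onto $L^2(\mu)$ that diagonalizes $H_r$. A prime on a measure denotes the density of its a.c. part. Put $\Sigma_r=\{\mu'>0\}$ and define the **time of flight**

$$\tau_x^r(E)=\pi\mu'(E)K_x(E),\qquad K_x(E)=\int_{0<y<x}u(y,E)^2\,dy\qquad(x>0).$$

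For $V=0$ one has $\tau^r_x(E)=x/(2\sqrt E)+O(1)$.

Let $N_x^r$ be $1/x$ times the eigenvalue counting measure of the Dirichlet restriction of $H$ to $(0,x)$. If $N_x^r$ converges vaguely as $x\to\infty$, its limit $N^r$ is the **right density of states**. The objects $H_l,\Sigma_l,\tau^l_x,N^l$ are defined by reflection.

### 1.3 New results

**Theorem 1 (time-of-flight law).** *For every $\psi\in\mathcal H_{\rm ac}(H)$,*

$$\lim_{t\to\pm\infty}\ \sup_{x>0}\ \Big\|\,\mathbf 1[X(t)\ge x]\,\psi-\mathbf 1[\tau_x^r\le |t|]\,P_r^\pm\psi\,\Big\|=0 .$$

*The same holds with $\mathbf 1[X(t)\le -x]$, $\tau^l_x$ and $P^\pm_l$.*

So the part of the wave that lies beyond $x$ at time $t$ consists of the energies whose time of flight to $x$ has elapsed.

**Theorem 2 (ballistic spreading).**

*(a) For every $\psi\in\mathcal H_{\rm ac}(H)$, with the supremum taken over intervals $I$,*

$$\lim_{v\downarrow0}\ \limsup_{|t|\to\infty}\ \sup_{|I|\le v|t|}\|\mathbf 1_I(X)\psi_t\|=0 .$$

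*In particular $\|\psi_t\|_{\infty}\to0$ in case (J).*

*(b) If $P_{\rm ac}\psi\neq0$, then for every $p>0$,*

$$\liminf_{|t|\to\infty}\,|t|^{-p}\int|x|^p|\psi_t(x)|^2dx>0 .$$

Together with the Radin–Simon upper bound [RaS], part (b) answers Open Question 4 of [DMY] affirmatively in the norm-growth and exponent senses.

Let $\mathcal D$ be $\ell^2$ in (J) and the form domain in (S). Let $A=i[H,X]$, which is bounded in (J) and equals $-2i\,d/dx$ in (S). For $\psi\in\mathcal D$ put

$$A_t\psi=\frac1t\int_0^te^{isH}Ae^{-isH}\psi\,ds .$$

On $\mathcal D\cap D(X)$ one has $X(t)=X+tA_t$, so there $\lim A_t\psi$ is the asymptotic velocity $\lim X(t)\psi/t$. *Strong ballistic transport* means that this limit exists and is nonzero.

**Theorem 3 (asymptotic velocity).**

*(a) Suppose $N^r$ and $N^l$ exist. Then $v_{r/l}=1/\big(\pi (N^{r/l})'\big)$ is finite and positive a.e. on $\Sigma_{r/l}$. For every $\psi\in\mathcal D\cap\mathcal H_{\rm ac}(H)$,*

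$$\lim_{t\to\pm\infty}A_t\psi=Q^\pm\psi,\qquad Q^\pm=\pm\big(v_r(H)P_r^\pm-v_l(H)P_l^\pm\big).$$

*The operators $Q^\pm$ on $\mathcal H_{\rm ac}(H)$ have no eigenvalues. In particular they have trivial kernel.*

*(b) Conversely, suppose $\lim_{t\to+\infty}A_t\psi$ exists for a single $\psi\in\mathcal D\cap\mathcal H_{\rm ac}(H)$ with $P_r^+\psi\ne0$. Then $N^r$ exists. The same holds on the left.*

Every uniformly almost periodic operator has a density of states [JM, AS]. This gives the following.

**Corollary.** *An almost periodic operator of type (J) or (S) has strong ballistic transport for every nonzero $\psi\in\mathcal D\cap\mathcal H_{\rm ac}(H)$.*

No smoothness, arithmetic or reducibility condition is needed, and no phase is excluded. Reflectionless Jacobi matrices with finite-gap or homogeneous spectrum are almost periodic and purely a.c. [SY]. So the corollary settles Open Question 5 of [DMY] and its Sodin–Yuditskii version. By [Av] it also covers all states of the subcritical almost Mathieu operator, for all frequencies and phases.

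For ergodic operators we can also treat the singular subspace, and allow strips and long-range hopping. Let $T$ be an invertible ergodic transformation of a standard probability space. Let $H_\omega$ be self-adjoint on $\ell^2(\mathbb Z;\mathbb C^d)$, with measurable matrix elements satisfying

$$H_{T\omega}(m,n)=H_\omega(m+1,n+1),\qquad \sum_n(1+|n|)\operatorname*{ess\,sup}_\omega\|H_\omega(0,n)\|<\infty .\tag{1.1}$$

**Theorem 4 (ergodic dichotomy).** *For almost every $\omega$:*

*(a) $A_t$ converges strongly on the whole space, to the same limit $Q$ as $t\to+\infty$ and as $t\to-\infty$;*

*(b) $\ker Q=\mathcal H_{\rm pp}(H_\omega)\oplus\mathcal H_{\rm sc}(H_\omega)$;*

*(c) $P_r^+=P_l^-=\mathbf 1[Q>0]$ and $P_l^+=P_r^-=\mathbf 1[Q<0]$.*

Part (b) answers Lebowitz's question for this class. Part (c) extends to it the dynamical reflectionlessness obtained in [BRS] for scalar ergodic operators.

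The time-averaged bound holds for all band matrices. Theorem 2 does not.

**Theorem 5 (sharpness).** *There are a bounded self-adjoint band matrix $H$ on $\ell^2(\mathbb Z)$, unitarily equivalent to the free Laplacian, a rapidly decaying unit vector $\psi$, and times $t_j\to\infty$ such that $\|X\psi_{t_j}\|/t_j\to0$.*

### 1.4 Method

The proof of Theorems 1–3 has three steps.

1. The Thouless formula gives a sharp speed limit. Energy $E$ cannot leave $(0,x)$ before time $\pi N'(E)x$.
2. Plancherel's theorem shows that the total time spent in $(0,x)$ is no larger than the speed limit forces it to be. So the particle is outside $(0,x)$ at most later times.
3. A return to $(0,x)$ at one instant would force a long stay in $(0,(1+\eta)x)$. This upgrades "most times" to "all times".

Matching a pointwise lower bound with a weak upper bound is a device from the theory of Christoffel functions [MNT, Si2]. The quantity $\tau_x$ is also the scale in the bulk universality theorems of [ALS, ELS]. Those theorems suggest Theorem 1, but we do not use them.

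## 2. Preliminaries

We use standard Weyl–Titchmarsh theory [Te]. We also use *boundary uniqueness*: two analytic functions on $\mathbb C_+$ with nonnegative imaginary part coincide if their boundary values agree on a set of positive Lebesgue measure.

In case (S), adding a constant to $V$ does not affect our statements. We may therefore assume

$$\int_I\big(|f'|^2+V|f|^2\big)\ge\tfrac12\int_I\big(|f'|^2+|f|^2\big)\qquad(|I|\ge1,\ f\in H^1(I)).\tag{2.1}$$

**Lemma 2.1.** *For the evolution generated by $H$ or $H_r$, for $\psi$ in the corresponding space $\mathcal D$, and for bounded real Lipschitz $\theta$,*

$$|\langle\psi_t,\theta\psi_t\rangle-\langle\psi_s,\theta\psi_s\rangle|\le C_\psi\operatorname{Lip}(\theta)\,|t-s| .$$

*Proof.* In (J), $\|[H,\theta]\|\le2\|a\|_\infty\operatorname{Lip}\theta$. In (S), for $\psi\in D(H)$, the time derivative is $2\operatorname{Im}\int\theta'\overline{\psi_t}\,\psi_t'$, and $\|\psi_t'\|^2\le2\|H^{1/2}\psi\|^2$ by (2.1). The general case follows by density. ∎

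In the rest of this section and in Section 3 we work on the right half-line. We put $h=H_r$ and $\psi_t=e^{-ith}\psi$, and drop the index $r$. Let $\chi_x=\mathbf 1_{(0,x)}$, and let $h_x$ be the Dirichlet restriction to $(0,x)$. In (J), a function evaluated at a non-integer $x$ is evaluated at $\lceil x\rceil$. The kernel of $(h-z)^{-1}$ is

$$G(x,y;z)=u(x,z)u_+(y,z)\qquad(x\le y),$$

where $u_+$ is the normalized Weyl solution.

**Lemma 2.2.** *Locally uniformly in $z\in\mathbb C\setminus\mathbb R$:*

*(a) $\|G(x,\cdot\,;z)\|\le C$ for all $x>0$;*

*(b) $|u(x,z)|\ge1/C$ for all $x\ge2$;*

*(c) $\|(1-\chi_x)(h-z)^{-1}\varphi\|\le C|\hat\varphi(z)|/|u(x,z)|$ whenever $\varphi=\chi_x\varphi$.*

*Proof.* Part (a) is trivial in (J). In (S) it follows from $|f(x)|\le\sqrt2\,\|h^{1/2}f\|$.

For $y\ge x$ we have

$$((h-z)^{-1}\varphi)(y)=\hat\varphi(z)u_+(y,z)=\hat\varphi(z)G(x,y;z)/u(x,z).$$

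This gives (c).

For (b) in (J), let $n=\lceil x\rceil$. Then $(h_x-z)\chi_xu=-a_{n-1}u(n,z)\delta_{n-1}$. Hence $1\le\|\chi_xu\|\le a_{n-1}|u(n,z)|/|\operatorname{Im}z|$.

For (b) in (S), let $u_0=u(\cdot,0)$ and $L(y)=\int_0^yu_0^2$. By (2.1),

$$L''(y)=2\int_0^y(u_0'^2+Vu_0^2)\ge L(y)\qquad(y\ge1).$$

So $L'$ increases on $[1,\infty)$, and both $L(x-1)$ and $L(x)-L(x-1)$ are at most $L'(x)=u_0(x)^2$. The functions $f_z=\chi_xu(\cdot,z)/u(x,z)$ therefore satisfy $\|f_0\|^2\le2$. Also $f_z=f_0+z(h_x-z)^{-1}f_0$, so $\|f_z\|\le C$. Since $\|\chi_1u(\cdot,z)\|$ is locally bounded below, (b) follows. ∎

### Limits of the density of states

For $x\ge2$ and $R\ge1$ we have $N_x([-R,R])\le C\sqrt R$. This is trivial in (J), and follows from (2.1) and min–max in (S). Hence every sequence $x_k\to\infty$ has a subsequence along which $N_{x_k}$ converges vaguely to some $N$. Along it, the transforms

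$$M_{N_{x_k}}(z)=\int\frac{dN_{x_k}(E)}{E-z}$$

converge to $M_N$ locally uniformly in $\mathbb C_+$.

Let $d\nu_x=x^{-1}K_x\,d\mu$.

**Lemma 2.3.** *(a) For bounded Borel $F$ and $x\le x'$, one has $0\le x'\nu_{x'}(F)-x\nu_x(F)\le C_F(x'-x+1)$.*

*(b) If $x_k\to\infty$ and $N_{x_k}\to N$ vaguely, then $\nu_{x_k}\to N$ vaguely.*

*Proof.* We have $\int u(y,E)^2|E-z|^{-2}d\mu(E)=\|G(y,\cdot\,;z)\|^2$. With Lemma 2.2(a) this gives (a).

The same identity shows that

$$\int \operatorname{Im}\frac1{E-z}\,x\,d\nu_x(E)=\operatorname{Tr}\big(\chi_x\operatorname{Im}(h-z)^{-1}\chi_x\big).$$

The corresponding integral against $xN_x$ is $\operatorname{Tr}\operatorname{Im}(h_x-z)^{-1}$. Decoupling $h$ at $x$ changes the resolvent by an operator of rank at most two and norm at most $2/\operatorname{Im}z$. So the two traces differ by at most $4/\operatorname{Im}z$. Thus the Poisson integrals of $\nu_{x_k}$ converge to that of $N$. Part (b) follows from compactness and uniqueness in the Herglotz representation. ∎

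The function $u(x,\cdot)$ is a polynomial or an entire function of order $1/2$. Its zeros are simple and are the eigenvalues of $h_x$. Therefore

$$\partial_z\log u(x,z)=-xM_{N_x}(z).\tag{2.2}$$

Put $\gamma_x(z)=x^{-1}\log|u(x,z)|$. Call a sequence $x_k\to\infty$ **admissible** if $N_{x_k}$ has a vague limit $N$ and $\gamma_{x_k}(i)$ has a limit in $[0,\infty]$. By Lemma 2.2(b), every sequence tending to infinity has an admissible subsequence.

Along an admissible sequence, (2.2) shows that $\gamma_{x_k}$ converges locally uniformly in $\mathbb C_+$ to a function $\gamma$. Either $\gamma\equiv\infty$, or $\gamma=\operatorname{Im}\Phi\ge0$ with $\Phi$ analytic and $\Phi'=-iM_N$. In the second case, the Herglotz representation gives $\beta\ge0$ and a positive measure $\kappa$ such that

$$\frac{\gamma(E+i\varepsilon)}\varepsilon=\beta+\int\frac{d\kappa(\lambda)}{(\lambda-E)^2+\varepsilon^2},\qquad-iM_N(z)=\beta+\int\frac{d\kappa(\lambda)}{(\lambda-z)^2}.$$

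In both cases the limit

$$\sigma(E)=\lim_{\varepsilon\downarrow0}\gamma(E+i\varepsilon)/\varepsilon\in[0,\infty]$$

is an increasing limit, so $\sigma$ is lower semicontinuous. By dominated convergence,

$$\sigma(E)<\infty\ \Longrightarrow\ M_N(E+i0)=i\sigma(E).\tag{2.3}$$

Since $\operatorname{Im}M_N(E+i0)=\pi N'(E)$ a.e., we have $\sigma\ge\pi N'$ a.e., with equality a.e. on $\{\sigma<\infty\}$.

## 3. Dynamics on the half-line

Assume $\mathcal H_{\rm ac}(h)\ne0$. In Lemmas 3.1–3.4, $(x_k)$ is admissible, with associated $N,\gamma,\sigma$.

**Lemma 3.1 (speed limit).** *Let $0\le s<\infty$ and $\psi\in\operatorname{Ran}\mathbf 1[\sigma>s]$. Then*

$$\sup_{|t|\le sx_k}\|(1-\chi_{x_k})\psi_t\|\to0 .$$

*Proof.* The set $O=\{\sigma>s\}$ is open. By density we may take $\psi=g(h)\varphi$, with $g\in C_c(O)$ and $\varphi$ compactly supported. Let $D(E)=\operatorname{dist}(E,\operatorname{supp}g)$, and choose $\delta>0$ with $F=\{D\le\delta\}\subset O$.

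By compactness and monotonicity there is $s'>s$ such that $\gamma(E+i\varepsilon)>s'\varepsilon$ for all $E\in F$ and all small $\varepsilon$. Fix such an $\varepsilon$ satisfying also

$$s\varepsilon+\varepsilon^2<\min(s'\varepsilon,\delta^2/2).\tag{3.1}$$

Write $x=x_k$ and define the entire function

$$g_x(z)=\sqrt{x/\pi}\int g(\lambda)e^{-x(z-\lambda)^2}d\lambda .$$

Then $g_x\to g$ uniformly on $\mathbb R$, so we may replace $g$ by $g_x$. For $z=E\pm i\varepsilon$ and $|t|\le sx$,

$$|e^{-itz}g_x(z)|\le C\sqrt x\,\exp\big(x(s\varepsilon+\varepsilon^2-D(E)^2)\big).$$

Cauchy's formula gives

$$(1-\chi_x)e^{-ith}g_x(h)\varphi=\frac1{2\pi i}\Big(\int_{\mathbb R+i\varepsilon}-\int_{\mathbb R-i\varepsilon}\Big)e^{-itz}g_x(z)\,(1-\chi_x)(h-z)^{-1}\varphi\,dz .$$

For $E\in F$ and large $k$ we have $|u(x,E\pm i\varepsilon)|\ge e^{s'\varepsilon x}$. By Lemma 2.2(c), the vector $(1-\chi_x)(h-z)^{-1}\varphi$ then has norm at most $Ce^{-s'\varepsilon x}$. For $E\notin F$ its norm is at most $\|\varphi\|/\varepsilon$. By (3.1), both contributions are exponentially small in $x$, uniformly in $|t|\le sx$. ∎

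For $\psi\in\mathcal H_{\rm ac}(h)$, let $\rho_\psi=|\hat\psi|^2\mu'$ be the density of $\mu_\psi$. Call $\psi$ **tame** for $N$ if there is a compact set $F$ such that $N|_F$ is a.c., and $\rho_\psi$ has a representative that vanishes off $F$ and is continuous on $F$. By Lusin's theorem and inner regularity, every $\psi\in\mathcal H_{\rm ac}(h)$ is a limit of tame vectors $\mathbf 1_F(h)\psi$. Tame vectors lie in $\mathcal D$.

**Lemma 3.2 (total time spent in the interval).**

*(a) For tame $\psi$ and $r\in\mathbb R$, put*

$$p_k(r)=\|\chi_{x_k}\psi_{rx_k}\|^2,\qquad p(r)=\|\mathbf 1[\sigma>|r|]\psi\|^2 .$$

*Then $p_k\to p$ in $L^1(\mathbb R)$, and $\int(\tau_{x_k}/x_k)\,d\mu_\psi\to\int\sigma\,d\mu_\psi<\infty$.*

*(b) For a.e. $E\in\Sigma$ we have $M_N(E+i0)=i\sigma(E)=i\pi N'(E)$. For each $s\in[0,\infty]$, the set $\Sigma\cap\{\sigma=s\}$ is Lebesgue null.*

*Proof.* We have $\psi_t(y)=\int e^{-itE}u(y,E)\hat\psi(E)\mu'(E)\,dE$. Plancherel's theorem in $t$ gives

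$$\int_{\mathbb R}p_k(r)\,dr=\frac1{x_k}\int_{\mathbb R}\|\chi_{x_k}\psi_t\|^2dt=2\int\frac{\tau_{x_k}}{x_k}\,d\mu_\psi\le2\pi\int\rho_\psi\,d\nu_{x_k}.\tag{3.2}$$

The function $\rho_\psi$ is bounded, upper semicontinuous and compactly supported. By Lemma 2.3(b) and tameness,

$$\limsup_k\int p_k\le2\pi\int\rho_\psi\,dN=2\int\pi N'\,d\mu_\psi<\infty .\tag{3.3}$$

Fix $r$, and let $\varphi=\mathbf 1[\sigma>|r|]\psi$ and $t=rx_k$. By Lemma 3.1,

$$\|\varphi\|^2=\langle\varphi_t,\psi_t\rangle=\langle\varphi_t,\chi_{x_k}\psi_t\rangle+o(1)\le\|\varphi\|\,p_k(r)^{1/2}+o(1).$$

Thus $\liminf p_k\ge p$ pointwise. Fatou's lemma, (3.3) and $\pi N'\le\sigma$ give

$$2\int\sigma\,d\mu_\psi=\int p\le\liminf\int p_k\le\limsup\int p_k\le2\int\pi N'\,d\mu_\psi\le2\int\sigma\,d\mu_\psi .$$

All these terms are therefore equal and finite. By dominated convergence, $(p-p_k)_+\to0$ in $L^1$. Together with $\int p_k\to\int p$ and (3.2), this proves (a).

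Since tame vectors are dense, $\sigma<\infty$ a.e. on $\Sigma$. Now (2.3) gives the first assertion of (b).

Lemma 2.1 with $\theta(y)=(1-y/x_k)_+$ gives $\liminf p_k(r)\ge\|\psi\|^2-C_\psi|r|$. So (3.3) forces $N\ne0$. Since $M_N(iy)\to0$ as $y\to\infty$, the function $M_N$ is not constant. By (2.3) and boundary uniqueness, $\{\sigma=s\}$ is null for every finite $s$. ∎

**Lemma 3.3.** *For every $\psi\in\mathcal H_{\rm ac}(h)$, $\tau_{x_k}/x_k\to\sigma$ in $\mu_\psi$-measure.*

*Proof.* We may assume that $\psi$ is tame. Fix $s>0$, and put $\varphi=\mathbf 1[\sigma>s]\psi$ and $T=sx_k$. Define

$$\varphi^E=\frac1{2T}\int_{-T}^Te^{itE}\varphi_t\,dt,\qquad f_k(E)=\widehat{\chi_{x_k}\varphi^E}(E)=\frac1{2T}\int_{-T}^Te^{itE}\,\widehat{\chi_{x_k}\varphi_t}(E)\,dt .$$

By Lemma 3.1 and Minkowski's inequality, $f_k\to\hat\varphi$ in $L^2(\mu)$. Hence $|f_k|^2\mu'\to\rho_\varphi$ in $L^1(dE)$. By Fejér's theorem,

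$$\rho_k(E):=\frac T\pi\|\varphi^E\|^2=\int\frac{\sin^2T(E-\lambda)}{\pi T(E-\lambda)^2}\,\rho_\varphi(\lambda)\,d\lambda$$

also tends to $\rho_\varphi$ in $L^1(dE)$. Cauchy–Schwarz gives $|f_k(E)|^2\le K_{x_k}(E)\|\varphi^E\|^2$, and hence

$$|f_k|^2\mu'\le\frac{\tau_{x_k}}{sx_k}\,\rho_k .$$

It follows that $(s-\tau_{x_k}/x_k)_+\to0$ in $\mu_\psi$-measure on $\{\sigma>s\}$.

Since $s$ is arbitrary, $(\sigma-\tau_{x_k}/x_k)_+\to0$ in $\mu_\psi$-measure. This function is dominated by $\sigma$, so it tends to zero in $L^1(\mu_\psi)$. With Lemma 3.2(a), we obtain $\tau_{x_k}/x_k\to\sigma$ in $L^1(\mu_\psi)$. ∎

**Lemma 3.4 (no return).** *Suppose $|t_k|/x_k\to s\in(0,\infty]$ and $\psi\in\mathcal H_{\rm ac}(h)\cap\operatorname{Ran}\mathbf 1[\sigma<s]$. Then $\chi_{x_k}\psi_{t_k}\to0$.*

*Proof.* Suppose not. Passing to a subsequence, assume $\|\chi_{x_k}\psi_{t_k}\|\ge2\delta>0$ for all $k$. By a diagonal argument, assume also that $x_k^\eta=(1+\eta)x_k$ is admissible for every $\eta\in\{1,\frac12,\frac13,\dots\}$. Denote its data by $N^\eta,\sigma^\eta$.

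By Lemma 2.3, $(1+\eta)N^\eta-N$ is a positive measure with mass $O(\eta)$ on each bounded set. By Lemma 3.2(b), $(1+\eta)\sigma^\eta\to\sigma$ in $\mu_\psi$-measure as $\eta\to0$. So we can fix $s'\in(0,s)$ and then $\eta$ such that

$$\mu_\psi\{(1+\eta)\sigma^\eta>s'\}<\delta^2 .$$

Choose a compact $F\subset\{(1+\eta)\sigma^\eta\le s'\}$ such that $\varphi=\mathbf 1_F(h)\psi$ is tame for $N^\eta$ and $\|\varphi-\psi\|\le\delta$. Lemma 3.2(a), applied to $\varphi$ and $(x_k^\eta)$, gives

$$\int_{|t|\ge s'x_k}\|\chi_{x_k^\eta}\varphi_t\|^2\,dt=o(x_k).\tag{3.4}$$

On the other hand, $\|\chi_{x_k}\varphi_{t_k}\|\ge\delta$. Take $\theta$ with $\chi_{x_k}\le\theta\le\chi_{x_k^\eta}$ and $\operatorname{Lip}\theta\le1/(\eta x_k)$. By Lemma 2.1 there is $c>0$, independent of $k$, such that

$$\|\chi_{x_k^\eta}\varphi_t\|^2\ge\delta^2/2\qquad\text{for }|t-t_k|\le cx_k .$$

For large $k$, at least half of this time interval lies in $\{|t|\ge s'x_k\}$. This contradicts (3.4). ∎

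**Proposition 3.5.** *Let $x_k\to\infty$, $N_{x_k}\to N$ vaguely, and $|t_k|/x_k\to s\in[0,\infty]$. For every $\psi\in\mathcal H_{\rm ac}(h)$,*

$$\lim_ke^{it_kh}\chi_{x_k}e^{-it_kh}\psi=\lim_k\mathbf 1[\tau_{x_k}>|t_k|]\psi=\mathbf 1[\pi N'>s]\psi .$$

*Proof.* It suffices to prove this along admissible subsequences. By Lemma 3.2(b), we may replace $\pi N'$ by $\sigma$, and

$$\psi=\mathbf 1[\sigma>s]\psi+\mathbf 1[\sigma<s]\psi .$$

The first summand is zero if $s=\infty$. Otherwise it is the limit of $\mathbf 1[\sigma>s']\psi$ as $s'\downarrow s$, and Lemma 3.1 applies to each of these vectors. The second summand is zero if $s=0$, and otherwise Lemma 3.4 applies to it. This identifies the first limit.

The second limit follows from Lemma 3.3, because $\mu_\psi\{\sigma=s\}=0$. ∎

## 4. Proofs of Theorems 1–3

We return to the whole line by the decoupling method of [LPPZ]. Let $H_\infty=H_l\oplus H_r$, with an additional one-dimensional summand at the origin in (J). The resolvents of $H$ and $H_\infty$ differ by an operator of finite rank. So the wave operators

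$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_\infty}P_{\rm ac}(H_\infty)$$

exist and are complete [RS, §XI.3], and $P_r^\pm=W_\pm\mathbf 1[X>0]W_\pm^*$. In particular, the spectral measure of $P_r^\pm\psi$ is carried by $\Sigma_r$.

Let $t_k\to\pm\infty$, and let $x_k,N,s$ be as in Proposition 3.5. With $U_k=e^{it_kH}e^{-it_kH_\infty}$,

$$\mathbf 1[X(t_k)\ge x_k]=U_k\big(e^{it_kH_\infty}\mathbf 1[X\ge x_k]e^{-it_kH_\infty}\big)U_k^* .$$

Each of the three factors converges strongly on the relevant a.c. subspace. So for $\psi\in\mathcal H_{\rm ac}(H)$, Proposition 3.5 and intertwining give

$$\lim_k\mathbf 1[X(t_k)\ge x_k]\psi=\lim_k\mathbf 1[\tau^r_{x_k}\le|t_k|]P_r^\pm\psi=\mathbf 1[\pi N'\le s]P_r^\pm\psi .\tag{4.1}$$

This holds trivially if $\mathcal H_{\rm ac}(H_r)=0$.

If instead $(x_k)$ is a bounded positive sequence, both limits in (4.1) equal $P_r^\pm\psi$. Indeed, $\tau^r_x$ is finite a.e., and a.c. states leave bounded sets by local compactness and the Riemann–Lebesgue lemma.

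### Proof of Theorem 1

Every sequence $(x_k,t_k)$ with $x_k>0$ and $t_k\to\pm\infty$ has a subsequence of one of the two types just considered. Along it, the norm in Theorem 1 tends to zero. The statement on the left follows by reflection. ∎

### Proof of Theorem 2

(a) If the assertion fails, there are $t_k\to\pm\infty$ and intervals $I_k$ of length $o(|t_k|)$ with $\|\mathbf 1_{I_k}\psi_{t_k}\|$ bounded below. After splitting at the origin and reflecting if necessary, we may take $I_k=[x_k,x_k')$ with $x_k>0$.

Pass to a subsequence on which $|t_k|/x_k\to s\in[0,\infty]$, and on which both $(x_k)$ and $(x'_k)$ are of one of the two types above. Then also $|t_k|/x_k'\to s$. The vectors $\mathbf 1[X(t_k)\ge x_k]\psi$ and $\mathbf 1[X(t_k)\ge x_k']\psi$ have the same limit:

* If $s=\infty$, both limits are $P_r^\pm\psi$.
* If $s=0$, both limits are $0$, by Lemma 3.2(b).
* If $0<s<\infty$, then $x_k'/x_k\to1$. By Lemma 2.3, the two sequences give the same $N$ in (4.1).

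Hence $\mathbf 1_{I_k}\psi_{t_k}\to0$, a contradiction.

(b) Let $\varphi=P_{\rm ac}\psi$. Then

$$\|\varphi\|^2=\langle\varphi_t,\psi_t\rangle\le\|\mathbf 1[|X|<v|t|]\varphi_t\|\,\|\psi\|+\|\varphi\|\,\|\mathbf 1[|X|\ge v|t|]\psi_t\| .$$

By (a), there is $v>0$ such that $\|\mathbf 1[|X|\ge v|t|]\psi_t\|\ge\|\varphi\|/2$ for all large $|t|$. This proves (b). ∎

### Proof of Theorem 3

Fix a real $\theta_1\in C_c^\infty(\mathbb R)$ with $|\theta_1(y)|\le|y|$ and $\theta_1(y)=y$ on $[-1,1]$. Put $\theta_R(y)=R\theta_1(y/R)$.

**Lemma 4.1.** *For every $\psi\in\mathcal D$,*

$$\lim_{R\to\infty}\limsup_{|t|\to\infty}\|A_t\psi-\theta_R(X(t)/t)\psi\|=0 .$$

*Proof.* Let $\zeta(x)=\min\big(1,2|x|/(R|t|)\big)$. Lemma 2.1 applied to $\zeta^2$ gives

$$\limsup_{|t|\to\infty}\sup_{|s|\le|t|}\|\zeta\psi_s\|^2\le C_\psi/R .\tag{4.2}$$

Let $\Theta(x)=t\,\theta_R(x/t)$. Then

$$\theta_R(X(t)/t)\psi-A_t\psi=\theta_R(X/t)\psi+\frac1t\int_0^te^{isH}\big(i[H,\Theta]-A\big)\psi_s\,ds .$$

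The first term on the right tends to zero. The derivative $\Theta'$ is uniformly bounded and equals $1$ on $|x|\le R|t|$, and $\Theta''=O(1/(R|t|))$.

In (J), for large $|t|$, the integrand has norm at most $C\|\zeta\psi_s\|$. Then (4.2) finishes the proof.

In (S), the integrand has norm at most $C\|\mathbf 1_{|x|\ge R|t|}\psi_s'\|+o(1)$. The main term is bounded by the form norm of $\psi$, uniformly in $R,t,s$. So we may assume $\psi\in D(H)$. By (2.1),

$$\tfrac12\|(\zeta\psi_s)'\|^2\le\|H^{1/2}\zeta\psi_s\|^2=\operatorname{Re}\langle\zeta^2\psi_s,H\psi_s\rangle+\|\zeta'\psi_s\|^2\le\|\zeta\psi_s\|\,\|H\psi\|+o(1).$$

Again (4.2) finishes the proof. ∎

We shall also use the identity

$$\theta_R(y)=\int_0^\infty\Big(\theta_R'(c)\mathbf 1[y\ge c]-\theta_R'(-c)\mathbf 1[y\le-c]\Big)\,dc .\tag{4.3}$$

**Part (a).** Lemma 3.2(b) shows that $0<v_r<\infty$ a.e. on $\Sigma_r$, and that the level sets of $v_r$ in $\Sigma_r$ are null. The same holds on the left. Hence $Q^\pm$ has no eigenvalues.

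For $c>0$, formula (4.1) with $x_k=c|t_k|$ gives

$$\mathbf 1[X(t)\ge c|t|]\psi\to\mathbf 1[v_r\ge c]P_r^\pm\psi\qquad(t\to\pm\infty),$$

and similarly on the left. By (4.3) and dominated convergence, $\theta_R(X(t)/t)\psi\to\theta_R(Q^\pm)\psi$.

Since $A_t\psi$ is bounded, Lemma 4.1 shows that $\theta_R(Q^\pm)\psi$ stays bounded as $R\to\infty$. By Fatou's lemma $\psi\in D(Q^\pm)$, and so $\theta_R(Q^\pm)\psi\to Q^\pm\psi$. A second application of Lemma 4.1 gives $A_t\psi\to Q^\pm\psi$.

**Part (b).** Let $\varphi=P_r^+\psi$ and $\phi=\lim A_t\psi$. For $t>0$ put

$$\xi_t(E)=\sup\{x>0:\tau^r_x(E)\le t\}.$$

This is finite a.e. on $\Sigma_r$, because $u(\cdot,E)$ is square integrable on the right for only countably many $E$. Since $\tau^r_x$ is nondecreasing and left-continuous in $x$, we have $\tau^r_x\le t$ if and only if $x\le\xi_t$.

By Theorem 1 and (4.3),

$$P_r^+\theta_R(X(t)/t)\psi-\theta_R(\xi_t(H)/t)\varphi\to0 .$$

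Lemma 4.1 therefore gives

$$\lim_{R\to\infty}\limsup_{t\to\infty}\|P_r^+\phi-\theta_R(\xi_t(H)/t)\varphi\|=0 .$$

In particular, $P_r^+\phi=v(H)\varphi$ for some real $v\in L^2(\mu_\varphi)$. By Theorem 1 and (4.2), $\limsup_t\mu_\varphi\{\xi_t\ge Rt\}\le C/R$. It follows that $\xi_t/t\to v$ in $\mu_\varphi$-measure.

Let $N$ be the vague limit of $N^r_{x_k}$ along some sequence $x_k\to\infty$. For $c>0$, apply (4.1) with $t_k=x_k/c$. It shows that the indicator of $\{\xi_{t_k}/t_k\ge c\}$ converges in $\mu_\varphi$-measure to that of $\{1/(\pi N')\ge c\}$. Using all $c$ with $\mu_\varphi\{v=c\}=0$, we get $v=1/(\pi N')$ $\mu_\varphi$-a.e.

By Lemma 3.2(b), $M_N(E+i0)=i/v(E)$ for $\mu_\varphi$-a.e. $E$. The right side does not depend on $N$, and $\mu_\varphi$ is a nonzero a.c. measure. By boundary uniqueness, $N^r_x$ has only one limit point as $x\to\infty$. So it converges. ∎

**Example.** Pure a.c. spectrum alone does not give an asymptotic velocity. Let $V=0$ on $x\le0$ and $V(x)=1-\cos\log(1+x)$ on $x>0$. Since $V\ge0$ and the left half-line is free, $H$ is purely a.c.

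On the right we have $V'\in L^2$ and $V''\in L^1$. The Liouville–Green asymptotics show that $\Sigma_r$ contains a.e. $E>2$, and that

$$N_x^r((-\infty,E])=\frac1{\pi x}\int_0^x\sqrt{E-V}+o(1)\qquad(E>2).$$

The right side is asymptotic to a nonconstant periodic function of $\log x$. By Theorem 3(b), $A_t\psi$ has no limit as $t\to+\infty$ whenever $\psi\in\mathcal D$ and $P_r^+\psi\ne0$. So the answer to Open Question 4 of [DMY] is negative in the strong sense.

## 5. Proof of Theorem 4

Let $\mathcal M$ be the algebra of essentially bounded measurable families $B_\omega$ obeying the covariance relation in (1.1), modulo null sets. It is a von Neumann algebra with the faithful normal tracial state

$$\mathcal T(B)=d^{-1}\,\mathbb E\operatorname{tr}B_\omega(0,0).$$

It contains $H$ and $A$. By the standard measurability of spectral types [CL, Ch. V], it also contains the projection $P_{\rm s}$ onto the singular subspace of $H_\omega$.

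We use the following noncommutative individual ergodic theorem.

**Theorem (Lance [Lan]).** *Let $\alpha$ be an automorphism of a von Neumann algebra $\mathcal M$ that preserves a faithful normal state $\mathcal T$. For each $B\in\mathcal M$ there is $\bar B\in\mathcal M$ with the following property. For each $\varepsilon>0$ there is a projection $e\in\mathcal M$ with $\mathcal T(1-e)<\varepsilon$ and*

$$\Big\|\Big(\frac1n\sum_{k=0}^{n-1}\alpha^k(B)-\bar B\Big)e\Big\|\to0 .$$

We also need a trace identity of a kind familiar from the work of Helton and Howe [HH]. We include a proof.

**Lemma 5.1.** *Let $H=H^*$ and $B$ be bounded operators on a separable Hilbert space, with $J=i[H,B]$ trace class. Let $P$ be an orthogonal projection that commutes with $H$ and whose range lies in the singular subspace of $H$. Then $\operatorname{Tr}(JP)=0$.*

*Proof.* The projection $P$ is a strong limit of projections $P\mathbf 1_K(H)$, with $K$ compact and Lebesgue null. So assume $P=P\mathbf 1_K(H)$.

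Let $I_1,\dots,I_n$ be the intervals $[m\ell,(m+1)\ell)$, $m\in\mathbb Z$, that meet $K$. Then $n\ell\to0$ as $\ell\to0$. Put $P_j=P\mathbf 1_{I_j}(H)$. Subtracting the midpoint of $I_j$ from $H$ shows that $\|P_jJP_j\|\le\ell\|B\|$.

Write $J=J'+J''$, with $\operatorname{rank}J'=r<\infty$ and $\|J''\|_1\le\varepsilon$. Singular values satisfy $s_{r+i}(P_jJP_j)\le s_i(P_jJ''P_j)$. Hence

$$|\operatorname{Tr}JP|\le\sum_j\|P_jJP_j\|_1\le rn\ell\|B\|+\sum_j\|P_jJ''P_j\|_1\le rn\ell\|B\|+\varepsilon .$$

Let $\ell\to0$ and then $\varepsilon\to0$. ∎

**Proof of (a).** Let $\alpha_t(B)=e^{itH}Be^{-itH}$. Then $A_n=n^{-1}\sum_{k=0}^{n-1}\alpha_1^k(A_1)$. Lance's theorem gives $Q\in\mathcal M$ and projections $e_j$ such that $\mathcal T(1-e_j)<2^{-j}$ and $\|(A_n-Q)e_j\|\to0$ as $n\to\infty$.

By covariance, $\sum_j\mathbb E\|(1-e_{j,\omega})\delta\|^2<\infty$ for each standard basis vector $\delta$. So $e_{j,\omega}\to1$ strongly, almost surely. The $A_n$ are uniformly bounded, and therefore $A_{n,\omega}\to Q_\omega$ strongly, almost surely. Since $\|A_t-A_{\lfloor t\rfloor}\|=O(1/t)$, the same holds for real $t\to+\infty$.

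The maps $\alpha_t$ form a continuous unitary group on $L^2(\mathcal M,\mathcal T)$, and $A_t\to Q$ in this space by dominated convergence. By the mean ergodic theorem, $Q$ is the orthogonal projection of $A$ onto the invariant vectors. The same argument applies as $t\to-\infty$ and gives the same projection. This proves (a).

It also shows that $Q=Q^*$ commutes with $H$, and that

$$\mathcal T(QP)=\mathcal T(AP)\qquad\text{whenever }P\in\mathcal M\text{ commutes with }H .\tag{5.1}$$

Finally, $X(t)/t=X/t+A_t\to Q$ on $D(X)$. Hence $X(t)/t\to Q$ in the strong resolvent sense, and almost surely

$$\theta(X(t)/t)\to\theta(Q)\ \text{ strongly, for all bounded continuous }\theta\tag{5.2}$$

[RS, Theorems VIII.25 and VIII.20].

**Proof of (b).** Let $B=\mathbf 1[X>0]$ and $J_\omega=i[H_\omega,B]$. By (1.1), the matrix elements of $J_\omega$ are absolutely summable, with a deterministic bound. So $J_\omega$ is trace class. Since $\sum_m(B(m+j)-B(m))=j$, covariance gives, for every $P\in\mathcal M$,

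$$\mathbb E\operatorname{Tr}(J_\omega P_\omega)=\sum_jij\,\mathbb E\operatorname{tr}\big(H_\omega(0,j)P_\omega(j,0)\big)=d\,\mathcal T(AP).\tag{5.3}$$

Take $P=P_{\rm s}\mathbf 1[Q>0]$. This is a projection commuting with $H$. By (5.1), (5.3) and Lemma 5.1, $\mathcal T(QP)=0$. Since $QP\ge0$ and $\mathcal T$ is faithful, $QP=0$. The same argument applies to $\mathbf 1[Q<0]$. Hence $QP_{\rm s}=0$.

Conversely, fix $\omega$ and suppose $\ker Q\cap\mathcal H_{\rm ac}\neq0$. This subspace reduces $H$, so it contains a unit vector $\psi$ whose spectral density is bounded by some $M$. Plancherel's theorem gives $\int|\langle\delta,\psi_t\rangle|^2dt\le2\pi M$ for every unit vector $\delta$. By (5.2), $\|\mathbf 1[|X|\le vt]\psi_t\|\to1$ as $t\to+\infty$, for each $v>0$. Therefore

$$1\le\liminf_{L\to\infty}\frac1L\int_0^L\|\mathbf 1[|X|\le vL]\psi_t\|^2dt\le4\pi Mdv .$$

This is false for small $v$. (This last step is Guarneri's argument.)

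**Proof of (c).** By (b), the spectral measure of $Q$ in an a.c. state of $H$ has no atom at $0$. On such states, (5.2) therefore extends to $\theta=\mathbf 1_{(0,\infty)}$ and $\theta=\mathbf 1_{(-\infty,0)}$. Letting $t\to+\infty$ and $t\to-\infty$ gives (c). ∎

## 6. Proof of Theorem 5

We first build a wire in which a wave packet travels without spreading on the ballistic scale. Then we fold the wire back on itself.

**The wire.** Let $H$ be multiplication by $2\cos k=z+\bar z$ on $L^2(\mathbb T)$, where $z=e^{ik}$. Let $\mathsf H^2$ be the Hardy space and $\Pi$ the projection onto it. For $|\alpha|<1$ put $b_\alpha=(z-\alpha)/(1-\bar\alpha z)$. Given points $\alpha_0,\alpha_1,\dots$ in the disc, define

$$B_n=z^{2n}\quad(n\le0),\qquad B_{n+1}=z\,b_{\alpha_n}B_n\quad(n\ge0).$$

The spaces $\mathcal K_n=B_n\mathsf H^2\ominus B_{n+1}\mathsf H^2$ are two-dimensional, and $L^2(\mathbb T)=\bigoplus_{n\in\mathbb Z}\mathcal K_n$.

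We have $z\mathcal K_n\subset B_n\mathsf H^2$ and $z\mathcal K_n\perp zB_{n+1}\mathsf H^2\supset B_{n+2}\mathsf H^2$. Thus $z\mathcal K_n\subset\mathcal K_n\oplus\mathcal K_{n+1}$, and $H$ is block tridiagonal.

Let $Y$ be the operator equal to $n$ on $\mathcal K_n$. Then

$$\|\mathbf 1[Y\ge n]f\|=\|\Pi(\overline{B_n}f)\| .\tag{6.1}$$

For $n\ge1$, the range of $\mathbf 1[|Y|\ge n]$ contains only Fourier frequencies of modulus at least $n$. Hence $\|Y^pf\|\le\|\partial_k^pf\|$ for all $p\in\mathbb N$.

Fix a smooth unit vector $\psi$ supported in $\Gamma=[\pi/3,2\pi/3]$. It lies in every $D(Y^p)$, and $\|Y^2\psi_t\|=O(t^2)$ as $t\to\infty$.

**Choice of the zeros.** The derivative of $\arg b_\alpha(e^{ik})$ is the Poisson kernel $(1-|\alpha|^2)/|e^{ik}-\alpha|^2$. Every continuous nonnegative function of mean one is a uniform limit of equal-weight averages of Poisson kernels. To see this, take its Poisson integral at a radius near $1$ and discretize.

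Apply this to such a function that equals $2\sin k-1$ on $\Gamma$. For each $j\ge1$ we obtain a product $C_j$ of $p_j$ factors of the form $zb_\alpha$, such that

$$\big|p_j^{-1}(\arg C_j)'(k)-2\sin k\big|\le\frac1{2j+1}\qquad(k\in\Gamma).\tag{6.2}$$

Start with $n_0=0$. In stage $j$, repeat the factors of $C_j$ periodically $3jm$ times, where $m=m_j$ is a large integer. Thus $n_j=n_{j-1}+3jp_jm$. Put

$$t_j=2jp_jm,\qquad n_j^\pm=n_{j-1}+(2j\pm1)p_jm .$$

Then

$$\overline{B_{n_j^\pm}}\,\psi_{t_j}=e^{im\Phi_\pm}\,\overline{B_{n_{j-1}}}\,\psi,\qquad\Phi_\pm=-4jp_j\cos k-(2j\pm1)\arg C_j .$$

Since $2\sin k\ge\sqrt3$ on $\Gamma$, (6.2) gives $\Phi_+'<0<\Phi_-'$ there.

The amplitude $\overline{B_{n_{j-1}}}\psi$ is smooth and independent of $m$. One integration by parts shows that the $q$-th Fourier coefficient of the displayed function is $O(1/(m+|q|))$, for $q\ge0$ in the case $+$ and for $q<0$ in the case $-$. By (6.1), we can choose $m_j\ge n_{j-1}$ so large that

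$$\|\mathbf 1[Y\notin[n_j^-,n_j^+)]\psi_{t_j}\|\le1/j .\tag{6.3}$$

**Folding.** Define $F:\mathbb Z\to\mathbb Z$ by $F(n)=n$ for $n\le0$. On the three consecutive thirds of $[n_{j-1},n_j]$, give $F$ the slopes $+1,-1,+1$. Then $|F(n)|\le|n|$, and every integer has between one and three preimages.

Since $F(n_{j-1}+t_j)=F(n_{j-1})$, we have

$$|F|\le n_{j-1}+p_jm_j\le t_j/j\qquad\text{on }[n_j^-,n_j^+).$$

By (6.3) and Cauchy–Schwarz,

$$\|F(Y)\psi_{t_j}\|^2\le(t_j/j)^2+\|Y^2\psi_{t_j}\|/j=O(t_j^2/j).$$

Choose an orthonormal basis of each $\mathcal K_n$. Enumerate all these vectors by $\mathbb Z$ in nondecreasing order of $F(n)$, giving the index $0$ to a vector with $F(n)=0$. Each level of $F$ contains at most six vectors, and $H$ connects only equal or adjacent levels. So in this basis $H(i,i')=0$ for $|i-i'|>11$, and $|X|\le6|F(Y)|+5$.

Thus $\psi$ decays faster than any power, and $\|X\psi_{t_j}\|/t_j\to0$. ∎
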